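\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FM}{\mathfrak{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\step}{\subsection{\texorpdfstring{\!\!\!}{}}}

\begin{document}
\title[$P=W$ and symplectic monodromy]{$P=W$ and symplectic monodromy for Lagrangian fibrations of hyper-K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the $P=W$ identity for compact hyper-K\"ahler manifolds from cohomology to the manifold itself, by realizing the symplectic monodromy of a degeneration as a fiberwise translation of any given Lagrangian fibration. We also prove a converse for all maximally unipotent degenerations, with a correction factor that cannot be removed in general.
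\end{abstract}

\maketitle

\step
All varieties are complex. Let $M$ be a compact irreducible hyper-K\"ahler manifold of dimension $2n$, projective or not, and let $\pi: M \to B$ be a Lagrangian fibration onto a normal projective variety. Nothing is assumed about the singular fibers or the singularities of $B$. We write $P_\bullet H^*(M,\BQ)$ for the perverse filtration of $\pi$, indexed as in \cite{HLSY}.

A smooth function on the preimage of an open subset of $B$ is \emph{basic} if it is constant on the fibers. A real symplectic form $\omega$ on $M$ is \emph{adapted} to $\pi$ if the smooth fibers are $\omega$-Lagrangian. An example is $\im\sigma$, where $\sigma$ is a holomorphic symplectic form. For an adapted form, the Hamiltonian field of a basic function is tangent to the smooth fibers. By density, basic functions Poisson commute, so their flows preserve every fiber and are complete.

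A \emph{translation} of $(M,\omega,\pi)$ is a diffeomorphism of $M$ which, locally over $B$, is the time-one flow of a basic Hamiltonian. It preserves $\omega$ and each fiber, and it translates each smooth fiber in action-angle coordinates.

\step
By a projective degeneration we mean a flat projective family $f:\CM\to\Delta$ over a disk, with hyper-K\"ahler fibers over $\Delta^*$, together with a relatively ample class $h$. Let $N$ be the logarithm of the unipotent part of the monodromy on $H^2$. The degeneration has type I if $N=0$ and type III if $N^2\neq 0$.

Choose K\"ahler forms $\omega_t$ of class $h$ on the fibers over a circle in $\Delta^*$. By Moser's theorem, this family is the mapping torus of a symplectomorphism of $(\CM_t,\omega_t)$. This is the \emph{symplectic monodromy}, well defined up to symplectic isotopy.

Harder, Li, Shen, and Yin \cite{HLSY} associate with each projective $\pi: M\to B$ a type III degeneration such that
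\begin{equation}\label{PW}
P_kH^*(M,\BQ)=W_{2k}H^*_{\mathrm{lim}}(\BQ)=W_{2k+1}H^*_{\mathrm{lim}}(\BQ)
\end{equation}
under an isomorphism of cohomology rings. Here $W_\bullet$ is the monodromy weight filtration. Our first result relates the map $\pi$ to the monodromy diffeomorphism itself.

\subsection{Theorem}\label{main}
--- \emph{Let $\pi:M\to B$ be any Lagrangian fibration. There are an adapted symplectic form $\omega$, a type III projective degeneration $f:\CM\to\Delta$ of manifolds deformation equivalent to $M$, and a symplectomorphism $(M,\omega)\simeq(\CM_t,\omega_t)$, under which}
\begin{enumerate}
\item[(a)] \emph{the symplectic monodromy is a translation of $(M,\omega,\pi)$;}
\item[(b)] \emph{the identity \eqref{PW} holds.}
\end{enumerate}
\emph{Moreover, for some deformation $\pi':M'\to B'$ of $\pi$, which can be taken arbitrarily small, there is a single map $f^{-1}(\Delta^*)\to B'$ whose restriction to every fiber $\CM_t$ is a special Lagrangian fibration for the Ricci-flat metric, diffeomorphic over $B'$ to $\pi'$.}

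\step
One would like the same description for \emph{every} type III degeneration. After a finite base change this is true for the smooth monodromy, but it can fail for the symplectic one.

A \emph{wall class} of a polarized hyper-K\"ahler manifold $(X,h)$ is a primitive MBM class $\delta\in H^2(X,\BZ)$, in the sense of \cite{AV}, which is orthogonal to $h$ for the Beauville--Bogomolov--Fujiki form $q$. We do not require $\delta$ to have type $(1,1)$. On a $K3$ surface the wall classes are the $(-2)$-classes orthogonal to $h$. A type III degeneration has \emph{nonsingular limit} if no wall class killed by $N$ is orthogonal to the limiting Hodge line $\BC\sigma_{\mathrm{lim}}\subset H^2_{\mathrm{lim}}(\BC)$.

\subsection{Theorem}\label{converse}
--- \emph{Let $f:\CM\to\Delta$ be any type III projective degeneration. After a finite base change, there are a Lagrangian fibration $\pi:M\to B$, a holomorphic symplectic form $\sigma$ on $M$, a translation $\tau$ of $(M,\im\sigma,\pi)$, and a symplectomorphism $(M,\im\sigma)\simeq(\CM_t,\omega_t)$, under which \eqref{PW} and the following statements hold.}
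\begin{enumerate}
\item[(a)] \emph{The monodromy is smoothly isotopic to $\tau$.}
\item[(b)] \emph{Up to symplectic isotopy, the symplectic monodromy equals $\tau\psi=\psi\tau$, where $\psi$ is the symplectic monodromy of a type I degeneration. If $f$ has nonsingular limit, it equals $\tau$.}
\end{enumerate}
\emph{The factor $\psi$ is necessary: for some type III degeneration of $K3$ surfaces, no positive power of the symplectic monodromy is symplectically isotopic to a translation of any such $(M,\im\sigma,\pi)$.}

\step
The identity \eqref{PW} was conjectured by Harder \cite{Har}. After \cite{HLSY} it was revisited by Huybrechts and Mauri \cite{HM}, who asked for the geometry behind it, and extended to isolated singularities by Tighe \cite{Tig}. The closest geometric result is that of Engel and Mauri \cite[Corollary 1.4]{EM}, which builds on \cite{Li, BL, OO}. For $b_2\geq 5$, they show that each fiber near a type III limit rotates to a manifold with a holomorphic Lagrangian fibration, whose smooth fibers are isotopic to the vanishing tori. There the fibration depends on $t$ and is not prescribed in advance, and the monodromy diffeomorphism is not identified.

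Gross \cite{Gro} conjectured that monodromy at a large complex structure limit is a translation along the fibers of an SYZ fibration. He proposed this as the reason why Leray and weight filtrations agree. Theorems \ref{main} and \ref{converse} establish this picture for hyper-K\"ahler manifolds up to finite base change, in a form that does not require a section. For surfaces, smooth and symplectic fiberwise translations were studied by Farb--Looijenga \cite{FL} and Hacking--Keating \cite{HK}.

Our method is to rotate a closed loop of Tate--Shafarevich twists of $\pi$. These twists and their period lattices were developed in \cite{Mar14, Ver15, AR, Aba}, and the twists are known to be K\"ahler \cite{SV}. We need explicit K\"ahler and symplectic forms on them, so we construct what we use. The idea of rotating collapsing metrics to reach a large complex structure limit goes back to \cite{GW, OO}. Theorem \ref{converse} relies on the recent proof of the hyper-K\"ahler SYZ conjecture \cite{EM, OAI}, while Theorem \ref{main} does not.

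\step
Theorem \ref{main} lets the monodromy act on sheaves over $B$. Let $A$ be $\BZ$ or a field. A translation $\tau$ induces an automorphism $\tau^*$ of $R\pi_*A$. It is the identity locally on $B$, since there $\tau$ is isotopic to the identity through fiber-preserving maps. Thus it acts trivially on all perverse cohomology sheaves, and
\[
(\tau^*-1)\,P_kH^*(\pi^{-1}(U),A)\subset P_{k-1}H^*(\pi^{-1}(U),A)
\]
for every open $U\subset B$. One of the two properties defining the monodromy weight filtration therefore holds for $P_\bullet$ locally, integrally, and in every characteristic. The other, hard Lefschetz for the logarithmic monodromy, we take from \cite{HLSY}.

\step\label{setup}
We begin the proofs with some notation. Fix a finite morphism $B\to\BP^r$. The preimage in $M$ of an open set $U\subset\BP^r$ is denoted by $M_U$, and functions and forms on $\BP^r$ are tacitly pulled back. Let $\omega_B$ be a positive multiple of the Fubini--Study form whose class $\beta\in H^2(M,\BR)$ is rational. Then $q(\beta)=0$. The letter $\kappa$ stands for a K\"ahler form with $q(\kappa,\beta)=1$. We often use the same letter for a closed form and its class.

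We need the Fujiki relation $\int_M x^{2n}=c_Mq(x)^n$ and the following standard facts; see \cite[Section 1.4 and Theorem 2.1]{HM} and \cite{Tak}.
\begin{enumerate}
\item[(i)] The map $\pi$ is equidimensional, $\sigma$ pulls back to zero on a resolution of any fiber, and $R^1\pi_*\mathcal{O}_M$ is torsion free.
\item[(ii)] The map $\pi^*$ identifies $H^2(B,\BR)$ with $\BR\beta$. For a smooth fiber $F$, the kernel of $H^2(M,\BR)\to H^2(F,\BR)$ is $\beta^\perp$.
\end{enumerate}

Let $L\subset H^2(M,\BQ)$ be the space of classes vanishing on every fiber. We have $\beta\in L\subset\beta^\perp$. By the theory of weights, a class on $M$ vanishes on a fiber as soon as it vanishes on a resolution of that fiber (\cite[Proposition 8.2.7]{Del}, and \cite{Fuj} in the K\"ahler setting). Hence (i) gives
\begin{equation}\label{sigmaL}
\sigma\in L_\BC.
\end{equation}

We record one more consequence of (i).
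\begin{enumerate}
\item[(iii)] A closed $1$-form $a$ on $M_U$ which is exact on every smooth fiber is exact locally over $B$.
\end{enumerate}
Indeed, we may take $a$ real and $U$ Stein. The section of $R^1\pi_*\mathcal{O}_M$ defined by $a^{0,1}$ vanishes generically, hence everywhere. So $a^{0,1}$ is $\bar\partial$-exact, and $a=d\mu+d^c\nu$ with $\mu,\nu$ real and $\nu$ pluriharmonic. On any given fiber $\nu$ is constant, so its local pluriharmonic conjugates are locally constant along that fiber. Normalized to vanish there, they glue to a primitive of $d^c\nu$ near the fiber.

For a class $x$ defined near a smooth fiber $F$, let $x_F$ be the translation-invariant form on the torus $F$ representing it. By (ii), the form $\kappa_F$ is rational and independent of $\kappa$.

\subsection{Lemma}\label{fields}
--- \emph{For each $a\in H^1(M_U,\BR)$ there is a unique real holomorphic vector field $v_a$ on $M_U$ which is tangent to every smooth fiber $F$ and satisfies $\iota_{v_a}\kappa_F=a_F$. These fields commute and have the following properties.}
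\begin{enumerate}
\item[(a)] \emph{Locally over $B$, the form $\iota_{v_a}\sigma$ is the differential of a complex-valued basic function.}
\item[(b)] \emph{If $U$ is Stein, then $\Lie_{v_a}\kappa$ is $dd^c$-exact on $M_U$.}
\item[(c)] \emph{There is an integer $m>0$, depending only on $\kappa_F$, such that the flow of $mv_a$ is $1$-periodic whenever $a$ is integral.}
\end{enumerate}

\begin{proof}
Represent $a$ by a closed form. Over the smooth locus of $B$, consider the closed current
\[
\gamma=\pi_*(\sigma\wedge a\wedge\kappa^{n-1}).
\]
The integrand has types $(n+2,n-1)$ and $(n+1,n)$. So $\gamma$ has type $(1,0)$ and is a closed holomorphic $1$-form. Define a real holomorphic field $v$ by $\iota_v\sigma=\pi^*\gamma$. It extends to $M_U$ by equidimensionality and Hartogs' theorem, and it is tangent to the smooth fibers because they are Lagrangian.

Let $w$ be the invariant field on $F$ with $\iota_w\kappa_F=a_F$. Let $\xi$ be a lift along $F$ of a tangent vector to $B$. Since $\sigma|_F=0$ and $\iota_\xi\sigma|_F$ is a holomorphic $1$-form, we find
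\[
\sigma(v,\xi)=\int_F\iota_\xi\sigma\wedge\iota_w\kappa_F\wedge\kappa_F^{n-1}
=\frac1n\,\sigma(\xi,w)\int_F\kappa^n .
\]
Thus a constant real multiple of $v$ is the required $v_a$.

Uniqueness, commutativity, and (c) can be checked on the smooth fibers. For (c), choose $m$ so that $m\kappa_F^{-1}$ maps $H^1(F,\BZ)$ into $H_1(F,\BZ)$. The closed form $\iota_{v_a}\sigma$ has primitives locally over $B$ by (iii). They are holomorphic and hence basic, which proves (a).

Finally, $(\iota_{v_a}\kappa-a)^{0,1}$ is $\bar\partial$-closed, and its Dolbeault class vanishes on every smooth fiber. By torsion freeness it is $\bar\partial$-exact when $U$ is Stein. So $\iota_{v_a}\kappa=a+d\mu+d^c\nu$, and applying $d$ gives (b).
\end{proof}

The next lemma is a K\"ahler version of the averaging used for local torus actions in \cite{CG}.

\subsection{Lemma}\label{average}
--- \emph{Let $K_1,\dots,K_p\subset\BP^r$ be compact, and let $a_l\in H^1(M_{U_l},\BQ)$ for neighborhoods $U_l$ of $K_l$. For every $\kappa$ and all $C\gg0$, the class $\kappa+C\beta$ contains a K\"ahler form which is preserved by $v_{a_l}$ over a neighborhood of $K_l$, for all $l$.}

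\begin{proof}
By subdividing the $K_l$, shrinking the $U_l$, and clearing denominators, we may assume that $U_l$ is Stein and that $v_l=v_{a_l}$ generates a circle action. Suppose by induction that $\kappa$ is preserved by $v_k$ over a neighborhood $U'_k$ of $K_k$ for each $k<l$.

By Lemma \ref{fields}(b), the average of $\kappa$ under the flow of $v_l$ has the form $\bar\kappa=\kappa+dd^cG$ on $M_{U_l}$. Since the fields commute, $v_k$ preserves $\bar\kappa$ over $U'_k\cap U_l$. There $v_kG$ is pluriharmonic, hence constant on the fibers. It vanishes where $G$ is maximal on a smooth fiber, so $v_kG=0$.

Choose a cutoff $0\leq\chi\leq1$ supported in $U_l$ and equal to $1$ near $K_l$, and put
\[
\kappa'=\kappa+dd^c(\chi G)+C\omega_B.
\]
This form has the required invariance for all $k\leq l$. On a tangent vector $\xi$ with image $\bar\xi$ in $\BP^r$, its Hermitian form differs from that of $(1-\chi)\kappa+\chi\bar\kappa+C\omega_B$ by $O(|\xi||\bar\xi|)$, independently of $C$. So $\kappa'$ is K\"ahler for $C\gg 0$.
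\end{proof}

\step\label{cocycles}
We now attach cocycles of vector fields to the classes in $L$, on $M$ and on its small deformations. Let $\CX\to S$ be the Kuranishi family over the locus where $\beta$ stays of type $(1,1)$. We take $S$ small and contractible, and write $M_s$ for the fibers, with $M_0=M$. By local Torelli, $S$ is a neighborhood of $\BC\sigma$ in the quadric $\{q=0\}\subset\BP(\beta^\perp_\BC)$. By Matsushita \cite{Mat}, for a suitable choice of $B\to\BP^r$ the map $M\to\BP^r$ extends to $\CX\to\BP^r$. On $M_s$ the extension is a Lagrangian fibration $\pi_s:M_s\to B_s$ followed by a finite morphism.

The map $\CX\to\BP^r\times S$ is proper. After shrinking $S$, there is therefore a finite open cover $\{U_i\}$ of $\BP^r$ such that every class in $L$ vanishes on every $\CX_{U_i}$. For $\rho$ in a basis of $L$, choose a rational singular cocycle on $\CX$ representing $\rho$, with primitives $b_i$ on $\CX_{U_i}$, and set
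\[
a^\rho_{ij}=[b_i-b_j]\in H^1(\CX_{U_{ij}},\BQ).
\]
Extend this linearly to $\rho\in L_\BR$. On each $M_s$, the cocycle $(a^\rho_{ij})$ represents the image of $\rho$ in the Leray term $H^1(B_s,R^1\pi_{s*}\BR)$. Shrink the $U_i$ and $S$ to relatively compact subsets. Then the classes are defined near the closures, and they have bounded denominators for each rational $\rho$.

Lemma \ref{fields} gives fields $v^\rho_{ij}$ on each $M_s$, with $v^\rho_{ij}+v^\rho_{jk}=v^\rho_{ik}$. They depend smoothly on $s$. This is clear away from the union $Z$ of the fibers of $\CX\to\BP^r\times S$ on which the rank drops somewhere. The set $Z$ is analytic and contains no $M_s$. Since the fields are holomorphic on each $M_s$, Cauchy's formula on small circles avoiding $Z$ gives smoothness everywhere.

The integer $m$ of Lemma \ref{fields}(c) is independent of $s$, as general fibers of $\pi$ deform to fibers of $\pi_s$. Hence every $\rho\in L$ has a positive multiple for which all the $v^\rho_{ij}$ have $1$-periodic flows on all the $M_s$. We call such a class \emph{periodic}.

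\step
Through Proposition \ref{translation} we work on any one of the $M_s$ and omit $s$ from the notation. The space $L$ remains the one attached to $M_0$.

Call a form \emph{invariant} if it is preserved by all the $v^\rho_{ij}$, each over its set $U_{ij}$. By Lemma \ref{average} there is an invariant K\"ahler form $\kappa$. Let $\CZ$ be the sheaf on $B$ of $1$-forms on $M$ which are, locally over $B$, differentials of basic functions. Call a closed invariant $2$-form $\xi$ \emph{admissible} if it vanishes on the smooth fibers and all the $\iota_{v^\rho_{ij}}\xi$ are sections of $\CZ$. The forms $\re\sigma$, $\im\sigma$, and $\omega_B$ are admissible.

Let $\{\chi_k\}$ be a partition of unity subordinate to $\{U_k\}$. For $\rho\in L_\BR$, put $\theta_i=\sum_k\chi_kv^\rho_{ik}$ on $M_{U_i}$. Then $\theta_i-\theta_j=v^\rho_{ij}$, and $\theta_i$ commutes with every field $v_a$. For a closed invariant form $\xi$, the local expressions
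\begin{equation}\label{D}
D_\rho\xi=\Lie_{\theta_i}\xi=d\,\iota_{\theta_i}\xi=\sum_kd\chi_k\wedge\iota_{v^\rho_{ik}}\xi
\end{equation}
thus define a global closed invariant form. We compare $D_\rho$ with the operator
\[
N_\rho x=q(x,\beta)\rho-q(x,\rho)\beta
\]
on $H^2(M,\BR)$.

\subsection{Lemma}\label{classes}
--- \emph{Let $\xi$ be an invariant K\"ahler form or an admissible form. Then $D_\rho\xi$ is admissible, $D_\rho^3\xi=0$, and $[D_\rho\xi]=N_\rho[\xi]$.}

\begin{proof}
If $v$ is one of the fields $v^{\rho'}_{jl}$, then $\iota_vD_\rho\xi=-\sum_k\xi(v^\rho_{ik},v)\,d\chi_k$. The coefficients are locally constant, since the two fields commute and preserve the closed form $\xi$. So $D_\rho\xi$ is admissible. If $\xi$ is itself admissible, the coefficients vanish and $D_\rho^2\xi=0$. This proves the first two claims.

The local primitives $\iota_{\theta_i}\kappa$ of $D_\rho\kappa$ differ by the closed forms $\iota_{v^\rho_{ij}}\kappa$. By (iii) of Section \ref{setup}, these define the same sections of $R^1\pi_*\BR$ as the $a^\rho_{ij}$. The Leray spectral sequence and (ii) give $[D_\rho\kappa]\in\rho+\BR\beta$. For admissible $\xi$, the same argument gives $[D_\rho\xi]\in\BR\beta$.

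It remains to find the multiples of $\beta$. The derivation $D_\rho$ kills invariant forms of top degree, by \eqref{D} and $v^\rho_{ik}\chi_k=0$. Apply it to $(\kappa+\epsilon\xi)^{2n}$ and integrate. The Fujiki relation gives $q(\kappa+\epsilon\xi,D_\rho\kappa+\epsilon D_\rho\xi)=0$ for small $\epsilon$. Hence
\[
q(\kappa,D_\rho\kappa)=0,\qquad q(\kappa,D_\rho\xi)=-q(\xi,D_\rho\kappa)=-q(\xi,\rho),
\]
where we used $q(\xi,\beta)=0$. Since $q(\kappa,\beta)=1$, the lemma follows.
\end{proof}

\step\label{twists}
Fix $\rho\in L_\BR$. For $u\in\BR$, reglue the $M_{U_i}$ by the automorphisms $\exp(uv^\rho_{ij})$. This gives a complex manifold $M^u\to B$, a Tate--Shafarevich twist of $M$. Every invariant form $\xi$ descends to a form $\xi^u$ on $M^u$. In particular, $M^u$ carries the K\"ahler form $\kappa^u$ and the holomorphic symplectic form $\sigma^u$.

The flows $\exp(u\theta_i)$ glue to diffeomorphisms $\Phi^u:M\to M^u$ over $B$. We use them to identify cohomology groups. For $\xi$ as in Lemma \ref{classes}, we have $(\Phi^u)^*\xi^u=\xi+uD_\rho\xi+\frac12u^2D_\rho^2\xi$, and so
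\begin{equation}\label{orbit}
[\xi^u]=e^{uN_\rho}[\xi].
\end{equation}
If $\rho$ is periodic, then $M^{u+1}=M^u$, and the twists form a fiber bundle $E\to\BR/\BZ$.

\subsection{Proposition}\label{translation}
--- \emph{Let $\rho$ be periodic. The monodromy of $E$ acts on $H^2$ as $e^{N_\rho}$. If $\omega$ is an admissible symplectic form with $q(\omega,\rho)=0$, then $(E,\omega^u)$ is the mapping torus of a translation of $(M,\omega,\pi)$.}

\begin{proof}
The isometry $T=(\Phi^1)^*$ is unipotent, because $\Phi^1$ acts trivially on all the sheaves $R^k\pi_*\BR$. Let $H\subset H^2(M,\BR)$ be spanned by $\kappa$ and the admissible forms. By \eqref{orbit}, $T$ preserves $H$ and agrees there with $e^{N_\rho}$. As $H$ contains the positive three-plane $\langle\kappa,\re\sigma,\im\sigma\rangle$, the space $H^\perp$ is a negative definite complement. A unipotent isometry acts trivially on it. So does $e^{N_\rho}$, since $\beta,\rho\in H$. Thus $T=e^{N_\rho}$.

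The sheaf of basic functions is fine, and $\CZ$ is its quotient by $\BR$. Hence $H^1(B,\CZ)=H^2(B,\BR)$. The cocycle $(\iota_{v^\rho_{ij}}\omega)$ consists of the differences of local primitives of $D_\rho\omega$. Its class therefore pulls back to $\pm[D_\rho\omega]=\mp q(\omega,\rho)\beta=0$ on $M$, and it vanishes by (ii) of Section \ref{setup}. So there are sections $\zeta_i$ of $\CZ$ over $U_i$ with
\[
\zeta_i-\zeta_j=\iota_{v^\rho_{ij}}\omega.
\]
Define fields $w_i$ by $\iota_{w_i}\omega=\zeta_i$. Locally over $B$ they are Hamiltonian fields of basic functions, so they commute, and $w_i-w_j=v^\rho_{ij}$. The flows $\exp(uw_i)$ then glue to symplectomorphisms $(M,\omega)\to(M^u,\omega^u)$. At $u=1$ we obtain the required translation.
\end{proof}

\step\label{cohomology}
We next explain how \eqref{PW} will be obtained. Suppose that $M$ is identified with a fiber of a projective degeneration in such a way that $N=N_\rho$, for a rational class $\rho\in\beta^\perp$ with $q(\rho)>0$. We claim that \eqref{PW} holds.

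By \cite[Proposition 3.5]{Sol}, the logarithmic monodromy on all of $H^*$ is the action of $N_\rho$ through the Looijenga--Lunts--Verbitsky algebra. For projective $M$, it is shown in \cite[Sections 0.6--0.11]{HLSY} that the weight filtration of this operator satisfies \eqref{PW}. There $\rho$ is also taken orthogonal to a relatively ample class. This is arranged by adding a multiple of $\beta$, which does not change $N_\rho$.

The general case reduces to the projective one. By \eqref{sigmaL} we have $H^{1,1}(M,\BR)+L_\BR=H^2(M,\BR)$, so we can choose $\kappa$ and $\rho'\in L_\BR$ with $\kappa+\rho'$ rational. By Lemma \ref{average} and \eqref{orbit}, the twist $M^1$ defined by $\rho'$ has the K\"ahler classes $\kappa+\rho'+C\beta$ for $C\gg0$. It is therefore projective. Being diffeomorphic to $M$ over $B$, it has the same perverse filtration.

\step\label{moduli}
We collect three facts on moduli. Fix a polarized hyper-K\"ahler manifold $(X,h)$. Let $\CD\subset\BP(h^\perp_\BC)$ be its connected period domain, let $\Gamma$ be its polarized monodromy group, and let $\CD^\circ\subset\CD$ be the complement of the hyperplanes orthogonal to wall classes. We use global Torelli \cite{Ver13, Mar11} and the description of K\"ahler cones in \cite{AV}. They say that $\Gamma$ is arithmetic, that $\CD^\circ$ parametrizes the marked polarized deformations of $(X,h)$, and that the coarse moduli space is the Zariski open subset $\Gamma\backslash\CD^\circ$ of $\Gamma\backslash\CD$.

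\smallskip
(a) The complement of this open set has finitely many components. So the wall classes form finitely many $\Gamma$-orbits, and they satisfy $-C_0\leq q(\delta)<0$ for a constant $C_0$.

\smallskip
(b) The automorphisms acting trivially on $H^2$ form a finite group, which acts trivially on the Kuranishi space. The moduli stack $\FM$ is thus a gerbe with finite stabilizers over $[\Gamma\backslash\CD^\circ]$, and
\[
\pi_1(\FM)\to\pi_1([\Gamma\backslash\CD^\circ])
\]
is surjective with finite kernel. Symplectic monodromy is a representation of $\pi_1(\FM)$.

\smallskip
(c) After shrinking the disk and a finite base change, a polarized family over $\Delta^*$ extends to a projective degeneration, polarized by a multiple of $h$. Here is the standard argument. The period map extends to a map from $\Delta$ to the Baily--Borel compactification $Y$ by \cite{Bor}. Let $\mathcal{H}$ be the locus in the Hilbert scheme which parametrizes our manifolds, embedded by a fixed large multiple of $h$. Take a projective compactification $\overline{\mathcal{H}}$ mapping to both $Y$ and the full Hilbert scheme. Some component of $\overline{\mathcal{H}}\times_Y\Delta$ dominates $\Delta$ and meets $\mathcal{H}\times\Delta^*$. A general curve germ in it through a point over $0$ gives a flat projective family over a ramified cover of $\Delta$. Its nonzero fibers are isomorphic to the given ones. The space of polarized isomorphisms between the two families is finite, unramified, and surjective over the punctured disk. It therefore has a section after a further base change.

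\step\label{rotation}
We fix our convention for hyper-K\"ahler rotation. Let $k$ be a K\"ahler class on $(M,\sigma)$ with $q(k)=q(\im\sigma)$, represented by its Ricci-flat form. The same metric has another complex structure, with
\[
\text{K\"ahler form }\im\sigma\quad\text{and holomorphic symplectic form }k+i\re\sigma.
\]
We call it the \emph{rotation} of $(M,\sigma,k)$. The construction is reversible and depends smoothly on parameters. On a smooth fiber of $\pi$, the form $\im\sigma$ vanishes and $(k+i\re\sigma)^n=k^n$ is real. So $\pi$ becomes a special Lagrangian fibration on the rotation.

\step\label{proofA}
We now prove Theorem \ref{main}. In this section we construct $\omega$ and the translation, and in the next one the degeneration.

Fix $S$ and the cocycles of Section \ref{cocycles}. By \eqref{sigmaL}, we can choose a periodic class $\rho\in L$ with a positive multiple $\hat\rho$ close to $\re\sigma$. In particular $q(\rho)>0$. Multiplying $\sigma$ by a complex number close to $1$, we arrange that $q(\rho,\im\sigma)=0$. With $\rho$ now fixed, choose a rational class $h\in L\cap\rho^\perp$ very close to $\im\sigma$. Put $\rho'=h-[\im\sigma]\in L_\BR$ and
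\[
\omega=\im\sigma+D_{\rho'}\kappa+q(\kappa,\rho')\,\omega_B ,
\]
where $\kappa$ is a fixed invariant K\"ahler form. By Lemma \ref{classes}, $\omega$ is admissible and has class $h$. It tends to $\im\sigma$ as $\rho'\to0$, so it is symplectic. By Proposition \ref{translation}, the monodromy of $(E,\omega^u)$ is a translation of $(M,\omega,\pi)$.

For $0\leq\lambda\leq1$, project $(1-\lambda)\re\sigma+\lambda\hat\rho$ orthogonally to $h^\perp$, and rescale the result to a class $y_\lambda$ with $q(y_\lambda)=q(h)$. The class $y_\lambda+ih$ is isotropic, orthogonal to $\beta$, and close to $\sigma$. It is thus the class of a holomorphic symplectic form $\sigma_\lambda$ on $M_{s_\lambda}$, for a path $s_\lambda$ in $S$.

The bundles $E_s$ defined by $\rho$ on the $M_s$ form a smooth family over $S$, which we trivialize. By \eqref{orbit}, the fiberwise forms $\omega^u$ and $\im\sigma_\lambda^u$ all have class $h$. As $\rho'\to0$ we have $s_0\to0$, and both $\omega^u$ and $\im\sigma_0^u$ converge uniformly on $E$ to $\im\sigma^u$. For small $\rho'$, the segment between them therefore consists of fiberwise symplectic forms. Apply Moser's theorem along this segment and then along the path in $\lambda$. We get an isomorphism of symplectic bundles over the circle
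\begin{equation}\label{moser}
(E,\omega^u)\simeq(E_{s_1},\im\sigma_1^u).
\end{equation}

\step
Set $M'=M_{s_1}$ and $\sigma'=\sigma_1$. The class of $\sigma'$ is $c\rho+ih$, where $c>0$ and $c^2q(\rho)=q(h)$. Choose an invariant K\"ahler form $\kappa$ on $M'$, and put $\eta=[\kappa]-\frac12q(\kappa)\beta$. This class is isotropic and orthogonal to $\rho$ and $h$, and $q(\eta,\beta)=1$. Hence
\[
e^{iyN_\rho}\eta=\eta+\tfrac12y^2q(\rho)\beta+iy\rho .
\]
For real $y\gg0$, the real part is the class of the invariant K\"ahler form
\[
\kappa_y=\kappa+\tfrac12\big(y^2q(\rho)-q(\kappa)\big)\omega_B,
\]
and $q(\kappa_y)=y^2q(\rho)$.

For $z=u+iy$, let $X_z$ be the rotation of $\big((M')^u,(\sigma')^u,\frac cy\kappa_y^u\big)$. Its K\"ahler form is $\im(\sigma')^u$, of class $h$. By \eqref{orbit} its period is
\[
e^{uN_\rho}\Big(\frac cy\kappa_y+ic\rho\Big)=\frac cy\,e^{zN_\rho}\eta .
\]
Since $X_{z+1}=X_z$, we have a differentiable family over a punctured disk with coordinate $t=e^{2\pi iz}$. Its period map is holomorphic.

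This family is in fact holomorphic. Locally it is induced from a Kuranishi family by a differentiable map, and that map is holomorphic by local Torelli. Two such local presentations differ by a continuous family of biholomorphisms. Such a family is holomorphic, because the space of isomorphisms is unramified over the base.

After scaling, $h$ is integral. It is monodromy invariant, so it lifts to an integral class on the total space. The image of this class in $H^2(\mathcal{O})$ vanishes, since it does so on each fiber and the base is Stein. So $h$ is the class of a relatively ample line bundle. By Section \ref{moduli}(c), we obtain a projective degeneration $f:\CM\to\Delta$ after replacing $\rho$ and $\omega$ by positive multiples.

Over a circle, the family $(\CM_t,\omega_t)$ is the right-hand side of \eqref{moser}. This proves (a). By Proposition \ref{translation} we have $N=N_\rho$, and $N^2\eta=-q(\rho)\beta\neq0$. So $f$ has type III, and (b) follows from Section \ref{cohomology}. The maps $(M')^u\to B'$ give the last assertion by Section \ref{rotation}. This proves Theorem \ref{main}. \qed

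\step\label{walls}
We turn to Theorem \ref{converse}, and first locate the walls near the limit. After a base change, the monodromy of $f$ on $H^2$ is $e^N$. As $N^2\neq0$ and $h^\perp$ has signature $(2,b_2-3)$, we have the usual normal form $N=N_\rho$; see for instance \cite[Section 5]{EM}. Here $\beta\in h^\perp$ is an integral isotropic class, and $\rho\in\langle h,\beta\rangle^\perp$ is rational with $q(\rho)>0$.

Choose a rational isotropic class $\eta\in h^\perp$ with $q(\eta,\beta)=1$. The rational space $V=\langle h,\beta,\eta\rangle^\perp$ has exactly one positive direction, and we may assume $\rho\in V$. The domain $\CD$ is parametrized by
\[
p(z)=\eta+z-\tfrac12q(z)\beta,\qquad z=x+iy\in V_\BC,
\]
with $y$ in one component of $\{q>0\}$. We have $e^{wN}p(z)=p(z+w\rho)$. By the nilpotent orbit theorem \cite{Sch}, the period of $\CM_t$ is $p(w\rho+g(t))$, where $t=e^{2\pi iw}$ and $g:\Delta\to V_\BC$ is holomorphic. The limiting Hodge line is spanned by $p(g(0))$.

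Write a wall class as $\delta=a\eta+\delta_0+b\beta$. Then $a\in\BZ$, while $\delta_0$ and $b$ lie in fixed lattices in $V$ and $\BQ$. The hyperplane of $\delta$ has equation
\begin{equation}\label{wall}
b+q(\delta_0,z)-\tfrac12aq(z)=0.
\end{equation}
If $a\neq0$, this says that $q(\delta_0-az)=q(\delta)$. The imaginary part gives $\delta_0-ax\perp y$, so $q(\delta_0-ax)\leq0$. The real part then gives $q(\delta)\leq-a^2q(y)$. By Section \ref{moduli}(a),
\begin{equation}\label{horoball}
\text{no wall with $a\neq0$ meets the region $q(y)>C_0$.}
\end{equation}
Similar estimates appear in \cite{OO, EM}.

Now let $a=0$ and $z=w\rho+\zeta$, with $\zeta$ in a fixed ball $O$ centered at $g(0)$. Since $q(\delta_0)\geq-C_0$ and $V\cap\rho^\perp$ is negative definite, the norm of $\delta_0$ is at most a constant times $1+|q(\delta_0,\rho)|$. The imaginary part of \eqref{wall} reads
\[
\im(w)\,q(\delta_0,\rho)=-q(\delta_0,\im\zeta).
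\]
The numbers $q(\delta_0,\rho)$ form a discrete set. So this equation forces $q(\delta_0,\rho)=0$, that is $N\delta=0$, once $\im w$ exceeds a bound independent of $\delta$. Only finitely many $\delta_0$ remain, and \eqref{wall} defines finitely many hyperplanes $b+q(\delta_0,\zeta)=0$ meeting $O$. Shrink $O$ so that all of them pass through $g(0)$, and let $O^\circ$ be their complement. If the limit is nonsingular, then $O^\circ=O$.

After shrinking $\Delta$, the formula $(t,\zeta)\mapsto p(w\rho+\zeta)$ thus defines a map
\[
\Delta^*\times O^\circ\to[\Gamma\backslash\CD^\circ],
\]
along which $q(y)>C_0$. The period map of $f$ is its restriction to the graph of $g$. The loop $|t|=\epsilon$ is therefore homotopic to the product of the two commuting loops
\[
\ell_1:t\mapsto(t,g(\epsilon)),\qquad\ell_2:t\mapsto(\epsilon,g(t)).
\]

\step
We lift this factorization to $\FM$. Let $G\subset\pi_1(\FM)$ be the preimage of the group generated by $\ell_1$ and $\ell_2$. By Section \ref{moduli}(b), it is finitely generated with finite commutator subgroup. So its center has finite index. By the transfer, the $d$-th power map is then a homomorphism from $G$ to its center for all sufficiently divisible $d$, and it kills the finite kernel. Consequently, after a base change, the symplectic monodromy of $f$ is the commuting product of the monodromies along corresponding powers of \emph{any} lifts of $\ell_1$ and $\ell_2$.

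The loop $\ell_2$ comes from a holomorphic map $\Delta^*\to\CD^\circ$. A gerbe with finite stabilizers over $\Delta^*$ has a section, so this is the period map of a polarized family with trivial monodromy on $H^2$. By Section \ref{moduli}(c), a power of $\ell_2$ gives the symplectic monodromy $\psi$ of a type I degeneration. The mapping classes preserving a component of Teichm\"uller space act on $H^2$ with finite kernel \cite{Ver13, Loo}. Hence a power of $\psi$ is smoothly isotopic to the identity. If the limit is nonsingular, then $\ell_2$ is contractible, and a power of $\psi$ is symplectically isotopic to the identity.

It remains to treat $\ell_1$. Choose a very general point $z=x+iy=w\rho+\zeta$ coming from $\Delta^*\times O^\circ$, so that
\begin{equation}\label{general}
q(\delta_0-ax,y)\neq0\quad\text{for all nonzero }(a,\delta_0)\in\BQ\times V.
\end{equation}
By \eqref{wall}, \eqref{horoball}, and \eqref{general}, the points $p(x+u\rho+i\lambda y)$ lie in $\CD^\circ$ for all $u\in\BR$ and $\lambda\geq1$. So for each $\lambda\geq 1$, the loop $\ell_1$ is freely homotopic to
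\begin{equation}\label{loop}
u\mapsto p(x+u\rho+i\lambda y),\qquad 0\leq u\leq1.
\end{equation}

The polarized manifold with period $p(z)$ is the rotation of a triple $(M,\sigma,k)$ with
\[
\sigma=c\im p(z)+ih,\qquad k=c\re p(z),\qquad c=\sqrt{q(h)/q(y)}.
\]
Since $\im p(z)=y-q(x,y)\beta$, condition \eqref{general} shows that the rational $(1,1)$-classes on $M$ are the multiples of $\beta$. So the K\"ahler cone of $M$ is its positive cone, and $\beta$ is nef because $q(k,\beta)>0$. By the SYZ theorem \cite[Theorem 1.2]{EM}, \cite{OAI}, some positive multiple of any nonzero nef isotropic integral class is the pullback of an ample class under a Lagrangian fibration. This gives $\pi:M\to B$, and we are in the setting of Section \ref{setup}.

By \eqref{sigmaL}, the space $L^\perp$ consists of rational $(1,1)$-classes. Hence $L=\beta^\perp$, and $\rho\in L$. After a base change, $\rho$ is periodic. We have
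\[
\re p(x+i\lambda y)=\re p(z)+\tfrac12(\lambda^2-1)q(y)\beta.
\]
This class is K\"ahler on $M$ for all $\lambda\geq1$. For $\lambda\gg 0$ it contains an invariant K\"ahler form $\kappa$, by Lemma \ref{average}.

The rotations of $(M^u,\sigma^u,\frac c\lambda\kappa^u)$ now form a loop in $\FM$. It lifts \eqref{loop}, by \eqref{orbit} and the first part of Proposition \ref{translation}. Its underlying symplectic bundle is $(E,\im\sigma^u)$. As $q(h,\rho)=0$, the second part of that proposition shows that its monodromy is a translation $\tau$.

Transport along the path of base points identifies $(M,\im\sigma)$ with $(\CM_t,\omega_t)$, compatibly with the markings. Powers of translations are translations. So (a) and (b) of Theorem \ref{converse} follow after a sufficiently divisible base change, and \eqref{PW} follows from Section \ref{cohomology}.

\step
Finally, we give the example announced in Theorem \ref{converse}. Let $Q\subset\BP^4$ be a smooth quadric. Let $l_1,l_2$ define its tangent hyperplanes at general points $p_1,p_2$, and let $l_3$ be a general linear form. Consider the family of $K3$ surfaces
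\[
\CM_t=Q\cap\{l_1l_2l_3+tA_1+t^2A_2=0\},
\]
where $A_1,A_2$ are cubics, general subject to $A_1(p_2)=0$. The central fiber has nodes at $p_1$ and $p_2$. Elsewhere it has simple normal crossings, with two triple points. Small resolutions along the double curves give a minimal dlt model whose dual complex is a $2$-sphere. So the degeneration has type III \cite{KLSV}.

By the Morse lemma with parameters, near $p_j$ the family is
\[
x_1^2+x_2^2+x_3^2=\epsilon_j(t).
\]
The vanishing orders $e_j$ of $\epsilon_j$ at $0$ satisfy $e_1=1$ and $e_2\geq2$. Modifying a local potential, we may take $\omega_t$ to be a constant multiple of the Euclidean form in these coordinates. Then
\[
\Sigma_{j,t}=\sqrt{\epsilon_j(t)}\cdot S^2\subset\CM_t
\]
is a Lagrangian sphere for small $t$.

We use Seidel's grading argument \cite{Sei00}. A holomorphic volume form $\Omega$ assigns to each Lagrangian tangent plane the value $\Omega^2/|\Omega|^2\in S^1=\BR/\BZ$. A grading of the plane is a real lift of this value, called its phase. A symplectomorphism of a $K3$ surface lifts to graded planes, uniquely up to an integer shift. Changing the compatible complex structure and the volume form changes phases by a bounded amount. The Maslov index of two graded planes at a point is invariant under graded symplectomorphisms, and it differs from the difference of their phases by at most a universal constant.

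The residue form on $\CM_t$ is a unit times $dx_1\wedge dx_2/x_3$ near $p_j$. So the phase of $\Sigma_{j,t}$ increases by $e_j$ as $t$ goes around the circle. Hence the symplectic monodromy $\phi$ has a graded lift which takes $\Sigma_j=\Sigma_{j,t}$ to the shift $\Sigma_j[\pm e_j]$, up to Hamiltonian isotopy. The sign is the same for $j=1,2$.

Suppose that $\phi^d$, with $d>0$, is symplectically isotopic to a translation $\tau$ of some $(M,\im\sigma,\pi)$. Measure phases with a rotation of $M$, for which the smooth fibers have phase zero. Their union is connected and $\tau$ preserves each of them. So $\tau$ has a graded lift which preserves their graded tangent planes. For this lift there is an integer $c$ such that
\[
\tau(\Sigma_j)\simeq\Sigma_j[c\pm de_j],\qquad j=1,2.
\]
Compare an arbitrary graded plane with the tangent plane to the fiber, using the Maslov index. This shows that $\tau^k$ changes phases by an amount bounded independently of $k$, on the smooth fibers and hence everywhere by continuity. The Floer cohomology $HF^*(\Sigma_j,\tau^k\Sigma_j)$ therefore lies in a range of degrees independent of $k$.

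On the other hand, Floer cohomology of graded Lagrangian spheres in a $K3$ surface is invariant under Hamiltonian isotopy, and $HF^*(\Sigma_j,\Sigma_j)=H^*(S^2)$ over the Novikov field \cite{Sei00, Sei15}. So $HF^*(\Sigma_j,\tau^k\Sigma_j)$ is $H^*(S^2)$ shifted by $k(c\pm de_j)$. This forces $c\pm de_j=0$ for both $j$, contradicting $e_1\neq e_2$. The proof of Theorem \ref{converse} is complete. \qed

\end{document}
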